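\documentclass[a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\KK}{\mathcal K}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\bar\gamma}
\renewcommand{\r}{\varrho}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Universal profile for viscous gases]{A universal large time profile for viscous gases expanding into vacuum}
\author{Claude}
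\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large time behavior of a finite mass of gas governed by the compressible Navier--Stokes equations with constant viscosities, in the whole space of dimension two or three. After a time-dependent rescaling, the density of every finite energy weak solution converges strongly in $L^1$ to the indicator function of a ball. No smallness, symmetry or smoothness is assumed. For the pressure $\r^\gamma$, the radius of the ball grows like $t^{1/(d\gamma)}$. The result covers $\gamma>5/4$ in dimension three, and all $\gamma\ge1$ in dimension two (for data with a finite second moment), including the isothermal case. For $\gamma>1$ we also find the exact asymptotics of the energy. In dimension three, for $\gamma\ge3/2$ and localized data, we obtain the optimal rate of convergence. The proof uses an energy modulated by a velocity field built from the truncated pressure, together with a rearrangement inequality.
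\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the barotropic Navier--Stokes equations in $\R^d$, $d\in\{2,3\}$:
\begin{subequations}\label{NS}
\begin{align}
&\partial_t\r+\Div(\r u)=0,\label{NS1}\\
&\partial_t(\r u)+\Div(\r u\otimes u)+\nabla P(\r)=\mu\Delta u+(\nu-\mu)\nabla\Div u.\label{NS2}
\end{align}
\end{subequations}
The density $\r\ge0$ has finite mass $M>0$, and $u$ is the velocity. The viscosities $\mu,\nu>0$ are constant; in terms of the Lam\'e coefficients, $\nu=2\mu+\lambda$. The pressure law is
\begin{equation}\label{P}
P(\r)=\sum_{j=1}^J c_j\r^{\gamma_j},\qquad c_j>0,\qquad 1\le\gamma:=\gamma_1<\dots<\gamma_J=:\bg .
\end{equation}
The main examples are the isothermal law $P=c\r$ and the polytropic law $P=c\r^\gamma$. We ask at which speed such a cloud of gas spreads, and which shape it takes as $t\to\infty$.

Carles, Carrapatoso and Hillairet answered this question for isothermal fluids which are inviscid or have a viscosity proportional to the density. They showed in \cite{CCH1} that the density spreads at the scale $t\sqrt{\log t}$, with a Gaussian profile which does not depend on the data, and they constructed global weak solutions with this behavior in \cite{CCH2}. In their models, this rigidity is lost for polytropic pressures \cite{CCH3}.

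For the Newtonian system \eqref{NS}, the theory of large weak solutions is due to Lions \cite{Lions}, and to Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$ in dimension three. Recently the range was extended to $\gamma>4/3$ on the torus by Hong, Peng and Zhu \cite{HPZ}, and to $\gamma>9/8$ on $\R^3$, for data of finite mass and energy, by Liu and Zhang \cite{LZ}. For the isothermal equations in bounded planar domains, see \cite{PW,Yu2}. Less is known about large times. Results on convergence to equilibrium, such as \cite{FP}, give no profile here, because the only equilibrium of finite mass is the vacuum. For classical solutions of small energy, Li and Xin \cite{LiXin} proved upper bounds such as $\|P(\r(t))\|_{L^r}=O(t^{-1+1/r})$. Algebraic expansion rates are also known for the one-dimensional free boundary problem \cite{LXY}. We are not aware of an earlier identification of the asymptotic profile for \eqref{NS}, even for small smooth data. We prove that there is a universal profile, that it is a uniform ball, and that it is the same for isothermal and polytropic pressures.

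\smallbreak
The energy and the dissipation associated with \eqref{NS} are
\[
E(t)=\int_{\R^d}\Big(\frac12\r|u|^2+\Pi(\r)\Big),\qquad
D(u)=\int_{\R^d}\Big(\mu|\nabla u|^2+(\nu-\mu)(\Div u)^2\Big)\ge\min(\mu,\nu)\|\nabla u\|_{L^2}^2.
\]
Here $\Pi(\r)=\sum_jc_j\r^{\gamma_j}/(\gamma_j-1)$, the first term being replaced by $c_1\r\log\r$ if $\gamma=1$. Thus $\r\Pi'-\Pi=P$. We work with the usual notion of solution.

\begin{definition}\label{def}
A finite energy weak solution to \eqref{NS} is a pair $(\r,u)$ with the following properties.
\begin{itemize}
\item[i)] We have $0\le\r\in C([0,\infty);L^1)$ and, for every $T>0$,
\[
\r|u|^2,\ \Pi(\r)\in L^\infty(0,T;L^1),\qquad u\in L^2(0,T;H^1_{\rm loc}),\qquad \nabla u\in L^2(0,T;L^2).
\]
If $d=3$, then also $u\in L^2(0,T;L^6)$.
\item[ii)] Equations \eqref{NS} hold in $\mathcal D'((0,\infty)\times\R^d)$, and so does
\begin{equation}\label{renorm}
\partial_t\beta(\r)+\Div(\beta(\r)u)+\big(\r\beta'(\r)-\beta(\r)\big)\Div u=0,
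\end{equation}
for every $\beta\in C^1([0,\infty))$ which is constant for large arguments.
\item[iii)] The inequality $\frac{\dd}{\dd t}E+D(u)\le0$ holds in $\mathcal D'(0,\infty)$.
\end{itemize}
\end{definition}

We identify $E$ with a nonincreasing representative. If $d=2$ or $\gamma=1$, we always assume that $\r_0=\r(0)$ satisfies
\begin{equation}\label{moment}
\int_{\R^d}|x|^2\r_0<\infty .
\end{equation}
If $d=2$, the total momentum is conserved (Lemma~\ref{lem:crude}), and we work in the Galilean frame where
\begin{equation}\label{frame}
\int_{\R^2}\r u=0.
\end{equation}

The correct scaling is suggested by a formal argument. If inertia is dropped in \eqref{NS2}, then $u=\nu^{-1}\nabla\Delta^{-1}P(\r)$, and the density obeys $\nu\dot\r=-\r P(\r)$ along trajectories. All positive solutions of this ODE are equivalent as $t\to\infty$. Let therefore $B$ be the unit ball, and define $\tau$, $\bar\r$ and a new time $s$ by
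\begin{equation}\label{tau}
d\,\nu\,\frac{\dot\tau}{\tau}=P(\bar\r),\qquad \bar\r=\frac{M}{|B|\tau^d},\qquad\tau(0)=1,\qquad s=d\log\tau .
\end{equation}
Then $\bar\r\to0$ and $\frac{\dd}{\dd t}\big(1/P(\bar\r)\big)=\bar\r P'(\bar\r)/(\nu P(\bar\r))\to\gamma/\nu$. Hence, as $t\to\infty$,
\begin{equation}\label{asym}
\nu\dot s=P(\bar\r)\sim\frac{\nu}{\gamma t},\qquad
\tau\sim\Big(\frac M{|B|}\Big)^{1/d}\Big(\frac{c_1\gamma t}{\nu}\Big)^{1/(d\gamma)},
\end{equation}
and $t$ is comparable to $e^{\gamma s}$. We introduce the unknowns $(R,U)$ by
\begin{equation}\label{RU}
\r(t,x)=\bar\r(t)\,R\Big(s,\frac x\tau\Big),\qquad u(t,x)=\tau\dot s\;U\Big(s,\frac x\tau\Big).
\end{equation}
With $y=x/\tau$, equation \eqref{NS1} and the conservation of mass become
\begin{equation}\label{contR}
\partial_sR+\Div\Big(R\Big(U-\frac yd\Big)\Big)=0,\qquad\int_{\R^d}R=|B|.
\end{equation}
The expected limit is $R=\one_B$, with the velocity $U_*=\nabla\Delta^{-1}\one_B$. This field equals $y/d$ in $B$ and $y/(d|y|^d)$ outside.

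\begin{theorem}\label{thm:main}
Let $(\r,u)$ be a finite energy weak solution to \eqref{NS}, subject to the conventions \eqref{moment}--\eqref{frame}. Assume that $d=2$, or that $d=3$ and $\bg>5/4$. Then
\[
\|R(s)-\one_B\|_{L^1}\to0\quad\text{and}\quad\int_s^{s+1}\|\nabla(U-U_*)\|_{L^2}^2\,\dd s'\to0\qquad\text{as }s\to\infty.
\]
If $\gamma>1$, then moreover $R(s)\to\one_B$ in $L^\gamma$, and $E(t)\sim|B|\tau^d\,\Pi(\bar\r)$.

When $d=3$ and $\bg\le5/4$, the same conclusions hold provided that, for some $q>d/2$,
\begin{equation}\label{H}
\int_1^T\!\!\int_{\R^d}\r^q=O(T^{1+\eta})\quad\text{as }T\to\infty,\quad\text{for every }\eta>0.
\end{equation}
\end{theorem}

Condition \eqref{H} holds, for instance, if the density is bounded. We show in Proposition~\ref{prop:Lq} that it is automatic under the first assumption of the theorem. In the original unknowns, two cases read as follows.

\begin{corollary}
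$(1)$ Let $d=3$ and $P=c\r^\gamma$ with $\gamma>5/4$. Set $\r_*(t)=(\nu/(c\gamma t))^{1/\gamma}$, and define $r(t)$ by $\frac{4\pi}3r^3\r_*=M$. Every finite energy weak solution of mass $M$ satisfies, as $t\to\infty$,
\[
\big\|\r(t)-\r_*(t)\one_{|x|<r(t)}\big\|_{L^1(\R^3)}\to0,\qquad
E(t)\sim\frac{cM}{\gamma-1}\Big(\frac{\nu}{c\gamma t}\Big)^{1-1/\gamma}.
\]
$(2)$ Let $d=2$ and $P=c\r$. Every finite energy weak solution of mass $M$ and total momentum $Mv_0$ for which \eqref{moment} holds satisfies
\[
\Big\|\r(t)-\frac{\nu}{ct}\one_{|x-tv_0|^2<cMt/(\pi\nu)}\Big\|_{L^1(\R^2)}\to0.
\]
\end{corollary}

Our second result gives the rate of convergence. It applies throughout the Lions--Feireisl range.

\begin{theorem}\label{thm:rate}
Let $d=3$, $\gamma\ge3/2$, and let $(\r,u)$ be a finite energy weak solution with $\int|x|^{10}\r_0<\infty$. Then
\[
\big\|\r(t)-\bar\r(t)\one_{|x|<\tau(t)}\big\|_{L^1(\R^3)}\le C(1+t)^{-1/(3\gamma)},\qquad t\ge0.
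\]
The exponent is optimal: if $h\in\R^3$ is large enough, the translated solution $(\r,u)(t,x-h)$ also satisfies the reverse inequality for large $t$, with another positive constant.
\end{theorem}

The proof has two parts. In the first one, we show that inertia is negligible. The pressure of a weak solution is not known to be square integrable, so we compare $u$ with
\[
v=\nu^{-1}\nabla\Delta^{-1}P(\min(\r,k)),
\]
where $k$ is slightly larger than $\bar\r$. Subtracting from $E$ the potential energy of the truncated pressure and the cross term $\int\r u\cdot v$ completes a square. The resulting functional dissipates both $D(u-v)$ and the pressure in excess of $P(k)$. It is nonnegative up to a small constant, even if $\gamma=1$, when $E$ has no sign.

The second part uses only the continuity equation. We show that $R$ is eventually close to an indicator function and that no mass stays far from the origin. By the Riesz rearrangement inequality, the second moment of $R$ then relaxes to that of the unit ball. Among densities bounded by one and of mass $|B|$, only $\one_B$ has such a small second moment.

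\smallbreak
Several ingredients come from earlier work. The search for a universal profile through a rescaling driven by an ODE follows \cite{CCH1,CCH2}. Test functions of the form $\nabla\Delta^{-1}b(\r)$ belong to the theory of the effective viscous flux \cite{Hoff,Lions,FNP}, and $u-v$ is a truncated version of the effective velocity of \cite{Haspot}. The limit of vanishing inertia was studied on the torus, for finite times and well-prepared data, in \cite{Yu1}. For $P=c\r$, the limiting equation is the aggregation equation with Newtonian repulsion. Its solutions are known to approach a spherical patch, by Bertozzi, Laurent and L\'eger \cite{BLL} and Serfaty and V\'azquez \cite{SV}. Finally, the auxiliary Proposition~\ref{prop:Lq} is a viscous variant of the compensated integrability of Serre \cite{Serre}. Test fields coming from optimal transport were used for \eqref{NS} in \cite{HPZ}.

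\begin{remark}
Equation \eqref{NS2} is imposed in the whole space, vacuum included, as in \cite{Lions,LZ,LiXin}. In dimension three, viscosity then carries the momentum off to infinity, and the limiting ball does not drift.
\end{remark}

\begin{remark}
The theorems apply to any solution in the sense of Definition~\ref{def}, however it is obtained, and we prove no existence result. For $P=c\r^\gamma$ on $\R^3$, we refer to \cite{LZ}. In the part $9/8<\gamma\le5/4$ of their range, our result remains conditional on \eqref{H}. For the planar isothermal equations, the existence results \cite{PW,Yu2} concern bounded domains.
\end{remark}

\subsubsection*{Organization of the paper}
Section~\ref{sec:apriori} collects rough bounds, including \eqref{H}. The modulated energy is studied in Section~\ref{sec:mod}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:ball} and Theorem~\ref{thm:rate} in Section~\ref{sec:rate}. The appendix justifies the use of $v$ as a test function.

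\subsubsection*{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Constants implicit in $\lesssim$ may depend on the solution and on fixed parameters, but not on $t$, $s$ or $T$. The operator $\nabla\Delta^{-1}$ is the convolution with $x/(d|B||x|^d)$. We use the classical bounds
\begin{equation}\label{CZ}
\big\||\cdot|^{1-d}*f\big\|_\infty\lesssim\|f\|_1^{1/d}\|f\|_\infty^{1-1/d},\qquad
\|\nabla^2\Delta^{-1}f\|_r\lesssim\|f\|_r\quad(1<r<\infty).
\end{equation}

\section{A priori estimates}\label{sec:apriori}

From now on $(\r,u)$ is a fixed finite energy weak solution. We set $m=\r u$ and $\KK(t)=\int\r|u|^2$.

\subsection{First consequences of the definition}

We call $\beta:[0,\infty)\to\R$ \emph{admissible} if it is Lipschitz, piecewise $C^1$, affine for large arguments, and $\beta(0)=0$. At each corner, $\beta'$ may be taken to be either one-sided derivative.

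\begin{lemma}\label{lem:renorm}
For admissible $\beta$, equation \eqref{renorm} holds, and so does
\begin{equation}\label{renormR}
\partial_s\beta(R)+\Div\big(\beta(R)(U-y/d)\big)+\big(R\beta'(R)-\beta(R)\big)(\Div U-1)=0.
\end{equation}
Both may be integrated against Lipschitz weights which are constant outside a ball. In particular, the mass is conserved.
\end{lemma}

\begin{proof}
Subtracting a multiple of the continuity equation, we may assume that $\beta$ is constant for large arguments. Suppose first that $\beta$ is smooth. On compact time intervals, $(t,z)\mapsto\beta(z/\bar\r(t))$ is a $C^1$ limit of finite sums $\sum\chi_i(t)\beta_i(z)$, with all $\beta_i'$ supported in a fixed compact set. Applying \eqref{renorm} to each $\beta_i$, passing to the limit and changing variables gives \eqref{renormR}.

In general, we approximate $\beta$ by smooth functions whose derivatives converge to $\beta'$ pointwise and boundedly. Finally, $|\beta(z)|\lesssim z$ and $|z\beta'(z)-\beta(z)|\lesssim\min(z,1)$. Since $\r,m\in L^1$ and $\Div u\in L^2$, cut-offs in space can be removed by dominated convergence.
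\end{proof}

\begin{lemma}\label{lem:crude}
For almost every $t>0$,
\begin{equation}\label{crude}
\KK(t)+\int\big(P(\r)+|\Pi(\r)|\big)(t)+\int_0^t\|\nabla u\|_2^2\lesssim\log(2+t).
\end{equation}
If \eqref{moment} holds, then $\int\langle x\rangle^2\r(t)\lesssim(1+t)^3$. If $d=2$, then $\int m$ is constant.
\end{lemma}

\begin{proof}
Assume \eqref{moment} and set $\mathfrak m=(2+\int\langle x\rangle^2\r)^{1/2}$. Testing \eqref{NS1} with $\min(|x|,L)^2$ and letting $L\to\infty$ shows that $\mathfrak m$ is finite and $|\dot{\mathfrak m}|\le\KK^{1/2}$. If $\gamma>1$, then $\Pi\ge0$, and both bounds follow from the energy inequality.

If $\gamma=1$, we use $z\log(1/z)\le z\phi+e^{-\phi}$ with $\phi=(d+1)\log\langle x\rangle$. By Jensen's inequality, the negative part of $\Pi(\r)$ has integral at most $C\log\mathfrak m$. The energy inequality then bounds the left-hand side of \eqref{crude} by $C\log\mathfrak m$. Thus $\dot{\mathfrak m}\lesssim\mathfrak m^{1/3}$, whence $\mathfrak m\lesssim(1+t)^{3/2}$ and \eqref{crude}.

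If $d=2$, we test \eqref{NS2} with $\zeta(x/L)$, where $\zeta\in C_c^\infty$ equals one on $B$. The viscous term is bounded by $C\|\nabla u\|_{L^2(|x|>L)}$, and the other fluxes are $O(1/L)$. We let $L\to\infty$.
\end{proof}

\subsection{Space-time integrability of the density}

We first construct convex test functions with bounded Hessian. Let $Q(z)=|z|^2/2$ on $\R^n$.

\begin{lemma}\label{lem:convex}
Let $\K\ge I$ be a symmetric $n\times n$ matrix, and let $f\ge0$ be bounded, measurable and compactly supported. There exists $\theta\in C^{1,1}(\R^n)$, with $\theta\le Q$ and $0\le\nabla^2\theta\le\K$, such that:
\begin{itemize}
\item[i)] the set $\Omega=\{\theta<Q\}$ satisfies $|\Omega|\le\int f$, and $\|\nabla(\theta-Q)\|_\infty\le C_n|\Omega|^{1/n}$;
\item[ii)] almost everywhere, $\det(\K-\nabla^2\theta)=0$ or $\det\nabla^2\theta\ge f$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of functions $\phi\ge Q$ such that $\phi-Q\in L^1$ and $\phi(y)-\frac12y\cdot\K^{-1}y$ is convex. It contains $Q$. With $\phi^*\le Q$ the Legendre transform of $\phi$, we minimize over $\mathcal C$
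\[
\mathcal J(\phi)=\int(\phi-Q)\,\dd y-\int(Q-\phi^*)f\,\dd z .
\]

\noindent\textit{Step 1. Existence.} Young's inequality $\phi(y)+\phi^*(z)\ge y\cdot z$ reads
\begin{equation}\label{young}
(\phi-Q)(y)\ge(Q-\phi^*)(z)-\tfrac12|y-z|^2.
\end{equation}
With $h=\sup(Q-\phi^*)=\sup(\phi-Q)$, this gives $\mathcal J(\phi)\ge c_nh^{1+n/2}-h\int f$. A minimizing sequence thus satisfies $Q\le\phi_j\le Q+C$. By convexity, a subsequence converges locally uniformly, along with the Legendre transforms. By Fatou's lemma, the limit $\phi$ is a minimizer. We set $\theta=\phi^*$. Then $\theta\le Q$ and $0\le\nabla^2\theta\le\K$.

\medskip\noindent\textit{Step 2. Proof of} i). We have $\theta(z)=Q(z)$ if and only if $\phi(z)=Q(z)$, so $\Omega=\{\phi>Q\}$. For $h>0$, the function $\max(\phi-h,Q)$ belongs to $\mathcal C$, and its Legendre transform is at most $\theta+h$. By minimality, $h|\{\phi\ge Q+h\}|\le h\int f$. Letting $h\to0$ gives $|\Omega|\le\int f$.

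For $y=\nabla\theta(z)$, equality holds in \eqref{young}, so $(Q-\theta)(z)\ge\frac12|\nabla\theta(z)-z|^2$. By \eqref{young} again, $\Omega$ contains the open ball of center $z$ and radius $|\nabla\theta(z)-z|$. This proves the gradient bound.

\medskip\noindent\textit{Step 3. Proof of} ii). Let $z_0$ be a Lebesgue point of $f$ at which $\theta$ is twice differentiable and $\K-\nabla^2\theta(z_0)$ is positive definite. Take $\eps>0$ so small that $\mathbb M=\nabla^2\theta(z_0)+\eps I\le\K$, and set
\[
p_h(z)=\theta(z_0)+\nabla\theta(z_0)\cdot(z-z_0)+\tfrac12(z-z_0)\cdot\mathbb M(z-z_0)-h.
\]
On a small ball $B_0$ centered at $z_0$, independent of $h$,
\begin{equation}\label{bump}
h-\eps|z-z_0|^2\le\theta-p_h\le h-\tfrac\eps4|z-z_0|^2.
\end{equation}
For small $h>0$, the set $O_h=\{z\in B_0:p_h<\theta\}$ is thus compactly contained in $B_0$. Let $\tilde\theta=p_h$ on $O_h$ and $\tilde\theta=\theta$ elsewhere. The function $\frac12z\cdot\K z-\tilde\theta$ is convex, being locally a maximum of convex functions. Hence $\tilde\theta$ is an infimum of paraboloids with Hessian $\K$, and $\tilde\phi=\tilde\theta^*\ge\phi$ is a supremum of paraboloids with Hessian $\K^{-1}$.

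If $\tilde\phi(y)>\phi(y)$, the supremum defining $\tilde\phi(y)$ is attained at some $z\in O_h$. Then $y=\nabla p_h(z)$ and $(\tilde\phi-\phi)(y)\le(\theta-p_h)(z)$. Thus $\tilde\phi\in\mathcal C$. Since $\tilde\phi^*\le\tilde\theta$, minimality gives
\[
\int_{O_h}(\theta-p_h)f\le\int(\tilde\phi-\phi)\le\det\mathbb M\int_{O_h}(\theta-p_h).
\]
Letting $h\to0$ and using \eqref{bump}, we get $f(z_0)\le\det\mathbb M$. We conclude by letting $\eps\to0$.
\end{proof}

\begin{proposition}\label{prop:Lq}
For $1<q<\bg+\frac1{d+1}$ and $T\ge2$, we have $\int_1^T\!\int\r^q\lesssim T\log^2T$. In particular, \eqref{H} holds for some $q>d/2$ if $d=2$, or if $d=3$ and $\bg>5/4$.
\end{proposition}

\begin{proof}
Let $n=d+1$ and $z=(t,x)$. System \eqref{NS} reads $\Div_z\A=(0,\Div_x\mathbb S)$, where
\[
\A=\begin{pmatrix}\r&\r u^\top\\ \r u&\r u\otimes u+P(\r)I\end{pmatrix}\ge0,\qquad\mathbb S=\mu\nabla u+(\nu-\mu)(\Div u)I.
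\]
Fix $t_0\ge1$ and $h\ge1$, and put $\Lambda=\log(2+t_0)$, $\kappa=h^{1/n}$. Let $\Sigma$ be a bounded measurable subset of $\{t_0<t<t_0+1,\ \r\ge h\}$ on which $\r$ and $u$ are bounded. We shall bound $\Xi=\kappa h^{\bg}|\Sigma|$.

Apply Lemma~\ref{lem:convex} with $f=h^{\bg}\one_\Sigma$ and $\K=\operatorname{diag}(L,\kappa,\dots,\kappa)$, where $L\ge1$ satisfies $L\ge\kappa(P/\r+|u|^2)$ on $\Sigma$. We claim that
\begin{equation}\label{lower}
\A:\nabla^2\theta\gtrsim\kappa h^{\bg}\quad\text{a.e. on }\Sigma.
\end{equation}
Where $\det\nabla^2\theta\ge f$, this follows from $\A:\nabla^2\theta\ge n(\det\A\,\det\nabla^2\theta)^{1/n}$ and $\det\A=\r P^d$. At the other points, the nonnegative matrix $\K^{-1/2}\nabla^2\theta\,\K^{-1/2}$ has the eigenvalue one. So $\A:\nabla^2\theta$ is at least the smallest eigenvalue of $\K^{1/2}\A\K^{1/2}$. The inverse of that eigenvalue is at most
\[
\tr(\K^{-1}\A^{-1})=\frac1L\Big(\frac1\r+\frac{|u|^2}P\Big)+\frac d{\kappa P}\le\frac n{\kappa P},
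\]
which proves \eqref{lower}.

Set $\psi=\theta-Q$. We have $|\Omega|\le\Xi/\kappa$ and $\|\nabla\psi\|_\infty\lesssim\Xi^{1/n}$. The functions $\nabla\psi$ and $\nabla^2\psi$ are bounded and vanish a.e. outside $\Omega$. Hence $\int\Delta_z\psi=0$, that is, $\int_\Omega\Delta_z\theta=n|\Omega|$. Since $0\le\nabla_x^2\theta\le\kappa I$, we obtain
\[
\int|\nabla_x^2\psi|^2\lesssim\kappa\int_\Omega(1+\Delta_z\theta)\lesssim\Xi.
\]
Let $\chi(t)\ge0$ be a cut-off equal to one on $(t_0,t_0+1)$ and supported in $(t_0-1,t_0+2)$. By mollification and truncation in $x$, we may test the system with $\chi\nabla_z\psi$. This gives
\[
\int\chi\,\A:\nabla^2\theta=\int\chi\tr\A+\int\chi\,\mathbb S:\nabla_x^2\psi-\int\chi'\,(\r\,\partial_t\psi+m\cdot\nabla_x\psi).
\]
By \eqref{lower} and \eqref{crude}, $\Xi\lesssim\Lambda+\Lambda^{1/2}\Xi^{1/2}+\Lambda\Xi^{1/n}$, with a constant independent of $h$, $\Sigma$ and $L$. Hence $\Xi\lesssim\Lambda^2$. Taking the supremum over $\Sigma$,
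\[
\big|\{t_0<t<t_0+1,\ \r\ge h\}\big|\lesssim\Lambda^2h^{-\bg-1/n},\qquad h\ge1.
\]
Together with the conservation of mass, this proves the proposition.
\end{proof}

From now on we assume \eqref{H}, fix the corresponding $q>d/2$, and set
\[
N(t)=1+\int\r(t)^q .
\]

\subsection{A weighted inequality in the plane}

The next lemma replaces the Sobolev embedding when $d=2$.

\begin{lemma}\label{lem:plane}
Let $d=2$, $1\le j<\infty$ and $\eta>0$. For a.e. $t\ge1$ and every $f\in H^1_{\rm loc}$ with $\nabla f\in L^2$,
\[
\Big\|f-\frac1M\int\r f\Big\|_{L^j(\r\,\dd x)}\lesssim(tN(t))^\eta\|\nabla f\|_2 .
\]
\end{lemma}

\begin{proof}
Let $f_B$ be the mean of $f$ on $B$. The Poincar\'e--Sobolev inequality on the balls $2^iB$ gives $\int|f-f_B|^r\langle x\rangle^{-3}\lesssim\|\nabla f\|_2^r$ for every $r\in[1,\infty)$. By H\"older's inequality, for $\delta>0$,
\[
\int\r|f-f_B|^j\lesssim\|\nabla f\|_2^j\Big(\int\r^{1+\delta}\langle x\rangle^{3\delta}\Big)^{1/(1+\delta)}.
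\]
For small $\delta$, H\"older's inequality for the measure $\r\,\dd x$ bounds the last integral by a constant times $N^{\delta/(q-1)}(\int\langle x\rangle^2\r)^{3\delta/2}$. We use Lemma~\ref{lem:crude} and take $\delta$ small. Replacing $f_B$ by the mean with respect to $\r\,\dd x$ costs at most a factor two.
\end{proof}

\section{Decay of a modulated energy}\label{sec:mod}

Fix $\eta\in(0,1/10)$. For large $T$, define constants $a$, $k$, $\sigma$ by
\[
a=P(k)=T^{-1+2\eta},\qquad\sigma=a^2/k.
\]
Then $1/T\lesssim k\le1$ and $\sigma\ge T^{-2}$. On the time interval $(T/2,2T)$, set
\[
b=P(\min(\r,k)),\qquad v=\nu^{-1}\nabla\Delta^{-1}b,\qquad w=u-v.
\]
As $P(z)/z$ is nondecreasing, $b\le a\min(1,\r/k)$. Hence, by \eqref{CZ},
\begin{equation}\label{vbounds}
\|\nabla v\|_r\lesssim ak^{-1/r}\quad(1<r<\infty),\qquad\|\nabla v\|_2^2+\|v\|_\infty^2\lesssim\sigma.
\end{equation}
Let $\Pi_k=\Pi$ on $[0,k]$ and $\Pi_k(z)=\Pi(k)+\Pi'(k)(z-k)$ for $z>k$. We put $G=\Pi(\r)-\Pi_k(\r)\ge0$.

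\begin{proposition}\label{prop:mod}
For $T$ large enough,
\[
\operatorname*{ess\,sup}_{T<t<2T}\Big(\KK+\int G\Big)+\int_T^{2T}\Big(\|\nabla w\|_2^2+a\int(P(\r)-a)_+\Big)\dd t\lesssim T^{6\eta}\sigma.
\]
\end{proposition}

\subsection{The inertial terms}

By Lemma~\ref{lem:renorm}, $\partial_tb+\Div(bu)+g\Div u=0$, where $g=\r P'(\r)-P(\r)$ if $\r<k$ and $g=-a$ otherwise. Note that $|g|\lesssim b$. Testing \eqref{NS2} with $v$ gives, in $\mathcal D'(T/2,2T)$,
\begin{equation}\label{identity}
\frac{\dd}{\dd t}\int m\cdot v=\frac1\nu\int P(\r)\,b-\int b\Div u+I_1+I_2+I_3,
\end{equation}
where
\[
I_1=\int\r u\otimes u:\nabla v,\qquad I_2=-\frac1\nu\int m\cdot\nabla\Delta^{-1}\Div(bu),\qquad I_3=-\frac1\nu\int m\cdot\nabla\Delta^{-1}(g\Div u).
\]
Identity \eqref{identity} is justified in Appendix~\ref{app}. Each of the terms $I_j$ carries the small factor $a$.

\begin{lemma}\label{lem:inertia}
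For a.e. $t\in(T/2,2T)$,
\[
|I_1|+|I_2|+|I_3|+a\KK\lesssim T^\eta a\,N^{1/2}\KK^{1/2}\|\nabla u\|_2.
\]
\end{lemma}

\begin{proof}
We use $\|m\|_p\le\KK^{1/2}\|\r\|_{p/(2-p)}^{1/2}$ for $1\le p<2$. Below, $r$ is a fixed exponent, chosen large in terms of $q$ and $\eta$. In particular $k^{-1/r}\lesssim T^{\eta/4}$.

Let $d=3$. As $q>3/2$, we have $\|m\|_p\lesssim N^{1/2}\KK^{1/2}$ both for $p=6/5$ and for $1/p=5/6-1/r$. With the latter $p$,
\[
|I_1|\le\|m\|_p\|u\|_6\|\nabla v\|_r,\qquad
|I_2|+|I_3|+a\KK\lesssim a\|m\|_{6/5}\big(\|u\|_6+\|\nabla u\|_2\big).
\]
We conclude by \eqref{vbounds} and the Sobolev inequality.

Let $d=2$. By \eqref{frame} and Lemma~\ref{lem:plane}, $\|u\|_{L^j(\r\,\dd x)}\lesssim(TN)^{\eta/4}\|\nabla u\|_2$ for each fixed $j$. The case $j=2$ gives the bound on $a\KK$. By interpolation, $\|\r\|_p\lesssim N^{\eta/4}$ for $p$ close to one. The bounds on $I_1$ and $I_2$ then follow from
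\begin{gather*}
|I_1|\le\KK^{1/2}\|u\|_{L^4(\r\,\dd x)}\|\r\|_{r/(r-4)}^{1/4}\|\nabla v\|_r,\\
|I_2|\lesssim\|m\|_{r'}\|bu\|_r\le\|m\|_{r'}\,ak^{-1/r}\|u\|_{L^r(\r\,\dd x)}.
\end{gather*}
Finally, $f=\nabla\Delta^{-1}(g\Div u)$ satisfies $\|\nabla f\|_2\lesssim a\|\nabla u\|_2$. Since $\int m=0$, we may subtract any constant from $f$ in $I_3$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:plane} then bound $I_3$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mod}}\

\smallskip\noindent\textit{Step 1. Completing the square.} Set
\[
H=E-\int\Pi_k(\r)-\int m\cdot v+C_0\sigma=\frac12\KK+\int G-\int m\cdot v+C_0\sigma.
\]
By \eqref{vbounds}, $|\int m\cdot v|\le\frac14\KK+C\sigma$. We fix $C_0$, independent of $T$, so that
\begin{equation}\label{equiv}
\frac14\KK+\int G+\sigma\le H\le\KK+\int G+C\sigma.
\end{equation}
Since $\r\Pi_k'(\r)-\Pi_k(\r)=b$, Lemma~\ref{lem:renorm} gives
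\begin{equation}\label{Pik}
\frac{\dd}{\dd t}\int\Pi_k(\r)=-\int b\Div u.
\end{equation}
If $\gamma=1$, the function $\Pi_k$ is not Lipschitz at zero. In that case we replace it by its chord on $[0,\vartheta]$ and let $\vartheta\to0$, using $\r\log\r\in L^\infty_{\rm loc}L^1$.

The field $v$ is a gradient and $\nu\Div v=b$. Therefore
\[
D(w)=D(u)-2\int b\Div u+\frac1\nu\int b^2.
\]
Also $P(\r)b=b^2+a(P(\r)-a)_+$. The energy inequality, \eqref{identity} and \eqref{Pik} thus yield
\begin{equation}\label{dH}
\frac{\dd H}{\dd t}+D(w)+\frac a\nu\int(P(\r)-a)_+\le|I_1|+|I_2|+|I_3|.
\end{equation}

\noindent\textit{Step 2. Control of the potential part.} We claim that
\begin{equation}\label{Gbound}
\int G\lesssim\log T\int(P(\r)-a)_++\sigma N.
\end{equation}
Indeed, $G$ vanishes where $\r\le k$. Where $\r>k$, a term of \eqref{P} with $\gamma_j>1$ contributes at most $c_j(\r^{\gamma_j}-k^{\gamma_j})/(\gamma_j-1)$ to $G$. A linear term contributes
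\[
c_1\big(\r\log(\r/k)-\r+k\big)\le c_1(\r-k)\log(\r/k).
\]
Let $\ell=4/(q-1)$. Where $\r\le T^\ell$, this is at most $C(\r-k)\log T$. Where $\r>T^\ell$, it is at most $C\r^{(1+q)/2}\le CT^{-2}\r^q$. This proves \eqref{Gbound}. The same pointwise bounds and \eqref{crude} also give $H\lesssim\log T$ a.e. on $(T/2,2T)$.

\medskip\noindent\textit{Step 3. Gronwall's lemma.} Let $\omega=T^{-1+\eta}=aT^{-\eta}$. By \eqref{equiv} and \eqref{Gbound}, for large $T$,
\[
2\omega H\le2a\KK+\frac a{2\nu}\int(P(\r)-a)_++C\omega\sigma N.
\]
We add this to \eqref{dH}, and use Lemma~\ref{lem:inertia} together with $\|\nabla u\|_2\le\|\nabla w\|_2+C\sigma^{1/2}$:
\[
\frac{\dd H}{\dd t}+2\omega H+D(w)+\frac a{2\nu}\int(P(\r)-a)_+
\le CT^{-1+3\eta}N^{1/2}H^{1/2}\big(\|\nabla w\|_2+\sigma^{1/2}\big)+C\omega\sigma N.
\]
By Young's inequality,
\begin{equation}\label{gronwall}
\frac{\dd H}{\dd t}+\omega H+\frac12D(w)+\frac a{2\nu}\int(P(\r)-a)_+\le CT^{-2+6\eta}NH+CT^{-1+5\eta}\sigma N.
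\end{equation}
Now $\int_{T/2}^{2T}N\lesssim T^{1+\eta}$ by \eqref{H}. So the coefficient of $H$ on the right has bounded integral, and the last term has integral $O(T^{6\eta}\sigma)$. Gronwall's lemma gives, for a.e. $t\in(3T/4,2T)$,
\[
H(t)\lesssim e^{-T^\eta/4}\log T+T^{6\eta}\sigma\lesssim T^{6\eta}\sigma.
\]
Integrating \eqref{gronwall} from almost any time in $(3T/4,T)$ completes the proof.\qed

\subsection{The estimates in rescaled variables}

Let $P_s(z)=P(\bar\r z)/P(\bar\r)$. This is a convex combination of the powers $z^{\gamma_j}$, so that
\begin{equation}\label{Ps}
z^{\bg}\le P_s(z)\le z\quad(0\le z\le1),\qquad z^\gamma\le P_s(z)\le z^{\bg}\quad(z\ge1).
\end{equation}

\begin{corollary}\label{cor:resc}
Let $\eps=10^{-3}/\bg$. There are $s_0$ and a piecewise continuous function $K$ on $[s_0,\infty)$, with $1\le K(s)\lesssim e^{\eps s}$, such that
\[
F=P_s(\min(R,K)),\qquad V=\nabla\Delta^{-1}F,\qquad W=U-V
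\]
satisfy
\begin{equation}\label{W}
\int_s^{s+1}\Big(\|\nabla W\|_2^2+\int(R-K)_+\Big)\dd s'\lesssim e^{-(\gamma-\eps)s},\qquad s\ge s_0.
\end{equation}
Moreover, with $G$ defined at the level $k=K\bar\r$, for a.e. $s\ge s_0$,
\begin{equation}\label{kin}
\int R|U|^2\lesssim e^{(1-2/d+\eps)s},\qquad\frac{\KK+\int G}{\tau^dP(\bar\r)}\lesssim e^{-(\gamma-\eps)s}.
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:mod} with $\eta=\eps/(10\gamma)$ and $T=2^i$, $i$ large. On $[T,2T)$, put $K=k/\bar\r$. By \eqref{asym}, $P_s(K)$ is comparable to $T^{2\eta}$. Hence $1\le K\lesssim T^{2\eta}$, and
\[
T^{6\eta}\sigma\lesssim T^{10\eta}\tau^dP(\bar\r)^2 .
\]
We have $b=P(\bar\r)F$, $v=\tau\dot sV$ and $\|\nabla w\|_2^2\,\dd t=\dot s\,\tau^d\|\nabla W\|_2^2\,\dd s$. We also have $\KK=M|B|^{-1}\tau^2\dot s^2\int R|U|^2$. Finally $(P(\r)-a)_+\ge(a/k)(\r-k)_+$, so that $\int_T^{2T}\!\int(\r-k)_+\lesssim T^{6\eta}$. The estimates follow, because $\dot s$, $P(\bar\r)$, $1/T$ and $e^{-\gamma s}$ are comparable.
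\end{proof}

\section{Convergence to the ball}\label{sec:ball}

We say that $f(s)\ge0$ \emph{decays on average at rate $\lambda$} if $\int_s^{s+1}f\lesssim e^{-\lambda s}$. By \eqref{W}, $\|\nabla W\|_2$ decays on average at rate $(\gamma-\eps)/2$. We use the following consequence of Duhamel's formula. Suppose that $X'\le-\lambda_0X+f$ with $\lambda_0>0$. If $\int_s^{s+1}f\to0$, then $\limsup X\le0$. If $f$ decays on average at rate $\lambda\ne\lambda_0$, then $X\le Ce^{-\min(\lambda,\lambda_0)s}$.

We write $\tilde R=\min(R,1)$, and split $F=F_1+F_2$, with $F_1=P_s(\tilde R)\le\tilde R$ and $F_2=(F-1)_+$.

\subsection{Two properties of the ball}

\begin{lemma}\label{lem:ball}
$(1)$ If $0\le f\le1$, $\int f\le|B|$ and $|y|f\in L^1$, then
\[
\int f\,y\cdot\nabla\Delta^{-1}f\le\frac1d\int_B|y|^2.
\]
$(2)$ Let $2\le L\le\infty$ and $\zeta=\min(|y|,L)^2$. If $R\ge0$ and $\int R=|B|$, then
\[
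\|R-\one_B\|_1^2\lesssim\int(R-\one_B)\zeta+2\int(R-1)_+.
\]
\end{lemma}

\begin{proof}
$(1)$ By symmetrization, the left-hand side equals
\[
\frac1{2d|B|}\iint\frac{f(y)f(z)}{|y-z|^{d-2}}\,\dd y\,\dd z.
\]
This is largest for $f=\one_B$. For $d=2$ this is clear. For $d=3$, the Riesz rearrangement inequality \cite[Theorem~3.7]{LL} states that the integral does not decrease when $f$ is replaced by its symmetric decreasing rearrangement. The Newtonian potential of a nonnegative radial function is radially nonincreasing. The integral therefore does not decrease either when the two factors are then replaced, one after the other, by $\one_B$. For $f=\one_B$, the value is given by $U_*=y/d$ in $B$.

\smallskip
$(2)$ The function $\zeta-1$ takes values in $[-1,0]$ on $B$ and is nonnegative outside. As $\int(R-\one_B)=0$,
\[
\mathcal Q:=\int|\tilde R-\one_B|\,|\zeta-1|\le\int(R-\one_B)\zeta+\int(R-1)_+.
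\]
For $0<h\le1$, the set $\{|\zeta-1|<h\}$ has measure $O(h)$, so $\|\tilde R-\one_B\|_1\le Ch+\mathcal Q/h$. This norm is also at most $2|B|$. Hence $\|\tilde R-\one_B\|_1^2\lesssim\mathcal Q$. We conclude since $\|R-\tilde R\|_1=\int(R-1)_+\le|B|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\

\smallskip\noindent\textit{Step 1. High densities.} Let $Y(s)=\int(R-1)_+$. We apply \eqref{renormR} with $\beta(z)=(z-1)_+$. Since $\Div U=F+\Div W$ and $|\{R>1\}|\le|B|$, we obtain from \eqref{Ps}
\[
Y'=-\int_{R>1}(F-1)-\int_{R>1}\Div W\le-\gamma Y+\gamma\int(R-K)_++C\|\nabla W\|_2.
\]
By \eqref{W},
\begin{equation}\label{Y}
Y(s)\lesssim e^{-(\gamma-\eps)s/2}.
\end{equation}
Also, by \eqref{Ps},
\begin{equation}\label{F2}
F_2\le\bg K^{\bg}\min\big(1,(R-1)_+\big).
\end{equation}
With our choice of $\eps$, it follows that $\|F_2\|_1$, $\|F_2\|_2$ and $\|\nabla\Delta^{-1}F_2\|_\infty$ tend to zero. Since $F_1\le\tilde R$, we get from \eqref{CZ}
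\begin{equation}\label{Vbdd}
\sup_{s\ge s_0}\|V(s)\|_\infty<\infty.
\end{equation}

\noindent\textit{Step 2. Low densities.} For $\alpha,\vartheta\in(0,1)$, define an admissible function by $\beta(z)=\min(\vartheta^{\alpha-1}z,z^\alpha)-z$ on $[0,1]$ and $\beta=0$ on $[1,\infty)$. Let $I_\vartheta=\int\beta(R)$. By \eqref{renormR},
\begin{equation}\label{I0}
I_\vartheta'=(1-\alpha)\int_{\vartheta<R<1}R^\alpha(\Div U-1).
\end{equation}
On $\{R<1\}$ we have $F\le R\le R^{1-\alpha}$. Hence, for $s\ge s_0$,
\begin{equation}\label{I1}
I_\vartheta'+(1-\alpha)\int_{\vartheta<R<1}(R^\alpha-R)\le\Big(\int_{\vartheta<R<1}R^{2\alpha}\Big)^{1/2}\|\Div W\|_2.
\end{equation}
Take $\alpha=1/2$. The right-hand side is then integrable in $s$, uniformly in $\vartheta$. This has two consequences. First,
\[
(1-\vartheta^{1/2})\sup_{s\ge s_0}\int_{R\le\vartheta}R\le\vartheta^{1/2}\sup_{s\ge s_0}I_\vartheta\le\int\min\big(R(s_0),\sqrt{\vartheta R(s_0)}\big)+C\vartheta^{1/2},
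\]
and this tends to zero with $\vartheta$ by dominated convergence. Second, for each $\vartheta$, the function $\int_{\vartheta<R<1}(\sqrt R-R)$ is integrable on $(s_0,\infty)$.

Set $\delta(s)=\int\tilde R(1-\tilde R)$. Since
\begin{equation}\label{elem}
(1-\alpha)z(1-z)\le z^\alpha-z,\qquad0\le z\le1,
\end{equation}
these two facts imply $\int_s^{s+1}\delta\to0$. By \eqref{Ps},
\begin{equation}\label{RF}
\|R-F_1\|_1\le Y+\bg\,\delta,\qquad\text{and so}\qquad\int_s^{s+1}\|R-F\|_1\to0.
\end{equation}

\noindent\textit{Step 3. No mass remains far from the origin.} Put $\xi(s)=0$ if $d=3$, and $\xi(s)=|B|^{-1}\int RW$ if $d=2$. In the latter case, \eqref{frame} and the antisymmetry relation $\int FV=0$ give $\xi=|B|^{-1}\int(F-R)V$. In both cases, $\xi$ is bounded and $|\xi|\lesssim\|R-F\|_1$. We claim that
\[
Z(s)=\int R\,|W-\xi|
\]
decays on average at a positive rate. If $d=3$, then by \eqref{Vbdd}, \eqref{kin} and \eqref{Y},
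\[
Z\le\|\tilde R\|_{6/5}\|W\|_6+\int(R-1)_+\big(|U|+|V|\big)\lesssim\|\nabla W\|_2+e^{-(\gamma-\eps)s/4}\,e^{(1/6+\eps/2)s},
\]
which suffices since $\gamma\ge1$. If $d=2$, the Dirichlet integral is scale invariant, and Lemma~\ref{lem:plane} gives $Z\lesssim(tN)^\eta\|\nabla W\|_2$ for any $\eta>0$. By \eqref{H}, $\int_s^{s+1}N\,\dd s'\lesssim t^\eta$. The claim follows from \eqref{W} and the Cauchy--Schwarz inequality.

Let $L_0=d\sup_{s\ge s_0}\|V+\xi\|_\infty$. For $s_1\ge s_0$ and $r_1>0$, set
\[
r(s)=L_0+r_1e^{-(s-s_1)/d},\qquad\phi(s,y)=\min\big(1,(|y|-r(s))_+\big).
\]
Then $\partial_s\phi+(V+\xi-y/d)\cdot\nabla\phi\le0$ almost everywhere. By \eqref{contR},
\[
\int R\phi\,(s)\le\int R\phi\,(s_1)+\int_{s_1}^\infty Z,\qquad s\ge s_1.
\]
The right-hand side is as small as we wish if we choose first $s_1$ and then $r_1$ large. With $L=L_0+2$, we deduce
\begin{equation}\label{tail}
\Theta(s):=\int_{|y|>L}R\to0 .
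\end{equation}

\noindent\textit{Step 4. The second moment.} Let $X=\int(R-\one_B)\min(|y|,L)^2$. By \eqref{contR},
\[
X'=2\int_{|y|<L}R\,y\cdot(V+W)-\frac2d\Big(X+\int_B|y|^2-L^2\Theta\Big).
\]
The contribution of $W$ is $O(Z+|\xi|)$. With $f=\tilde R\,\one_{|y|<L}$, we write
\[
\int_{|y|<L}R\,y\cdot V=\int f\,y\cdot\nabla\Delta^{-1}f+\int f\,y\cdot\nabla\Delta^{-1}(F-f)+\int_{|y|<L}(R-1)_+\,y\cdot V.
\]
The first term is bounded by Lemma~\ref{lem:ball}(1). The second is $O(\|F-f\|_1)$, because $|\cdot|^{1-d}*(|y|f)$ is bounded. The third is $O(Y)$. Therefore
\[
X'\le-\frac2dX+C\big(\|R-F\|_1+Y+\Theta+Z\big).
\]
By Steps 1--3, $\limsup X\le0$. Lemma~\ref{lem:ball}(2) and \eqref{Y} now give $\|R(s)-\one_B\|_1\to0$.

\medskip\noindent\textit{Step 5. Velocity and energy.} By \eqref{Ps}, $F_1\to\one_B$ in $L^1$, hence in $L^2$. With Step 1, $F\to\one_B$ in $L^2$, that is, $\|\nabla(V-U_*)\|_2\to0$. The assertion on $U$ then follows from \eqref{W}.

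Assume $\gamma>1$. By homogeneity of each term of $\Pi$, we have $G\gtrsim P(\r)$ where $\r\ge2k$. So \eqref{kin} and \eqref{Ps} give, for a.e. $s$,
\begin{equation}\label{high}
\int_{R\ge2K}R^\gamma\lesssim e^{-(\gamma-\eps)s}.
\end{equation}
On $\{R<2K\}$, we have $|R-\one_B|^\gamma\lesssim|\tilde R-\one_B|+K^{\gamma-1}(R-1)_+$. Thus $R(s)\to\one_B$ in $L^\gamma$ outside a null set of times. The restriction is removed by continuity in $L^1$ and Fatou's lemma.

Next, $\Pi(\bar\r)$ is comparable to $P(\bar\r)$. By \eqref{kin}, outside a null set of times,
\[
\frac{E(t)}{\tau^d\Pi(\bar\r)}=\int\frac{\Pi_k(\bar\r R)}{\Pi(\bar\r)}\,\dd y+o(1).
\]
The integrand lies between $\tilde R^{\bg}$ and $\tilde R+CK^{\bg}(R-1)_+$, so the integral tends to $|B|$. As $E$ is monotone, the equivalence holds along all times.\qed

\section{The optimal rate in dimension three}\label{sec:rate}

We prove Theorem~\ref{thm:rate}, keeping the notation of Section~\ref{sec:ball}. Now $d=3$, $\xi=0$ and $\gamma\ge3/2$, so that $(\gamma-\eps)/2>0.749$. Since $\tau=e^{s/3}$, we must show that $\|R(s)-\one_B\|_1\lesssim e^{-s/3}$. To this end, we check that all the errors in the equation for the second moment decay faster than $e^{-2s/3}$.

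\medskip\noindent\textit{Step 1. Low densities.} By H\"older's inequality,
\[
\int\r_0^{1/4}\le\Big(\int\langle x\rangle^{10}\r_0\Big)^{1/4}\Big(\int\langle x\rangle^{-10/3}\Big)^{3/4}<\infty.
\]
We take $\alpha=1/4$ in the definition of $I_\vartheta$. Then $I_\vartheta(0)$ is bounded uniformly in $\vartheta$, and $\int_{\vartheta<R<1}R^{2\alpha}\le I_\vartheta+|B|$. By \eqref{I0} on $[0,s_0]$ and \eqref{I1} afterwards,
\[
I_\vartheta'\le(I_\vartheta+|B|)^{1/2}\big(\one_{s<s_0}\|\Div U\|_2+\one_{s\ge s_0}\|\Div W\|_2\big).
\]
So $I_\vartheta$ is bounded uniformly in $s$ and $\vartheta$. Letting $\vartheta\to0$ in \eqref{I1}, we find that $I=\int(\tilde R^{1/4}-\tilde R)$ satisfies $I'\le-\frac34I+C\|\nabla W\|_2$ in $\mathcal D'(s_0,\infty)$. By \eqref{elem}, \eqref{RF} and \eqref{Y}, for a.e. $s$,
\begin{equation}\label{RF1}
\|R-F_1\|_1\lesssim e^{-0.74s}.
\end{equation}

\noindent\textit{Step 2. Tails.} By \eqref{high} and $\gamma\ge3/2$, we have $\int R^{3/2}\lesssim K^{1/2}$. Hence
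\[
Z_2(s):=\Big(\int R|W|^2\Big)^{1/2}\le\|R\|_{3/2}^{1/2}\|W\|_6\lesssim K\|\nabla W\|_2
\]
decays on average at rate $0.74$. By Lemma~\ref{lem:crude}, weights of quadratic growth are allowed in \eqref{contR}. Since $|V|\le L_0/3$, the function $\Phi=\int R\,(|y|-L_0)_+^2$ satisfies
\[
\Phi'=2\int R\,(|y|-L_0)_+\frac y{|y|}\cdot\Big(V+W-\frac y3\Big)\le-\frac23\Phi+2\Phi^{1/2}Z_2.
\]
As $e^{s/3}Z_2$ is integrable, $\Phi\lesssim e^{-2s/3}$. In particular $\int R|y|^2$ is bounded. Moreover $0\le R-F_1\le R$, so by \eqref{RF1},
\begin{equation}\label{weighted}
\int\langle y\rangle(R-F_1)\le(1+L_0)\|R-F_1\|_1+\|R-F_1\|_1^{1/2}\Phi^{1/2}\lesssim e^{-0.7s}.
\end{equation}

\noindent\textit{Step 3. The second moment.} Let now $X=\int(R-\one_B)|y|^2$. Then
\[
X'=-\frac23\Big(X+\int_B|y|^2\Big)+2\int R\,y\cdot V+O(Z_2),
\]
and
\[
\int R\,y\cdot V=\int F_1\,y\cdot\nabla\Delta^{-1}F_1+\int F_1\,y\cdot\nabla\Delta^{-1}F_2+\int(R-F_1)\,y\cdot V.
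\]
The first term is at most $\frac13\int_B|y|^2$, by Lemma~\ref{lem:ball}(1). The third is controlled by \eqref{Vbdd} and \eqref{weighted}. For the second, we use $|y|\le|z|+|y-z|$ and the boundedness of $|\cdot|^{-1}*F_1$ and $|\cdot|^{-2}*F_1$. With \eqref{F2} and $(R-1)_+\le R-F_1$, this gives
\[
\iint\frac{|y|F_1(y)F_2(z)}{|y-z|^2}\,\dd y\,\dd z\lesssim\int\langle z\rangle F_2\lesssim K^{\bg}\int\langle z\rangle(R-F_1)\lesssim e^{-0.69s}.
\]
Thus $X'\le-\frac23X+f$, where $f$ decays on average at rate $0.69>2/3$. It follows that $X\le Ce^{-2s/3}$. Lemma~\ref{lem:ball}(2) with $L=\infty$, together with \eqref{Y}, gives $\|R-\one_B\|_1\le C/\tau$.

\medskip\noindent\textit{Step 4. Optimality.} The solution translated by $h$ has the rescaled density $R(s,\cdot-h/\tau)$. For $\tau\ge|h|$,
\[
\|R(\cdot-h/\tau)-\one_B\|_1\ge\|\one_B(\cdot-h/\tau)-\one_B\|_1-\|R-\one_B\|_1\ge\frac{c|h|-C}{\tau},
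\]
where $c>0$ is an absolute constant and $C$ is the constant of Step 3. It suffices to take $|h|>C/c$.\qed

\appendix
\section{Proof of identity \eqref{identity}}\label{app}

We denote by a subscript $\iota$ the convolution in $x$ with a smooth mollifier at scale $\iota$. On $(T/2,2T)$, we have $bu\in L^\infty L^1$ and $g\Div u\in L^2L^1$. Hence $\partial_tb_\iota=-\Div(bu)_\iota-(g\Div u)_\iota$ belongs to $L^2(L^1\cap L^\infty)$. By \eqref{CZ},
\[
v_\iota\in L^\infty W^{1,\infty},\qquad\nabla v_\iota\in L^\infty L^2,\qquad\partial_tv_\iota\in L^2L^\infty.
\]
We may thus test \eqref{NS2} with $\chi(t)\zeta(x/L)v_\iota$, where $\chi\in C_c^\infty(T/2,2T)$ and $\zeta\in C_c^\infty$ equals one on $B$.

The terms in which the cut-off is differentiated vanish as $L\to\infty$. For the convective and pressure terms, this holds because $\r|u|^2+P(\r)\in L^\infty L^1$. The viscous term is bounded by
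\[
C\|\nabla u\|_{L^2(|x|>L)}\,\big\|v_\iota\,\nabla(\zeta(\cdot/L))\big\|_2,
\]
and the second factor is $O(\|v\|_\infty)$ if $d=2$ and $O(\|v\|_6)$ if $d=3$. Since $v_\iota$ is a gradient, $\int\nabla u:\nabla v_\iota=\int\Div u\,\Div v_\iota$. We obtain
\[
\frac{\dd}{\dd t}\int m\cdot v_\iota=\frac1\nu\int P(\r)\,b_\iota-\int b_\iota\Div u+\int\r u\otimes u:\nabla v_\iota+\int m\cdot\partial_tv_\iota.
\]

Let $\iota\to0$. The functions $v_\iota$ and $b_\iota$ converge boundedly almost everywhere, and $b_\iota\to b$ in $L^2L^2$. This handles the left-hand side and the first two terms on the right.

The remaining terms are $I_1$, $I_2$, $I_3$ with one factor mollified. Each is a pairing between $L^p$ and $L^{p'}$ for some $1<p<\infty$, and the product of the two norms is at most $C_TN^{1/2}\KK^{1/2}\|\nabla u\|_2$, which is integrable in time. This is shown by the H\"older estimates in the proof of Lemma~\ref{lem:inertia}, except for $I_3$ when $d=2$. In that case we pair $m\in L^{r'}$ with $\nabla\Delta^{-1}(g\Div u)\in L^r$, using the Hardy--Littlewood--Sobolev inequality and $\|g\Div u\|_{2r/(r+2)}\le\|g\|_r\|\Div u\|_2$. Dominated convergence in time gives \eqref{identity}.

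\begin{thebibliography}{99}

\bibitem{BLL} A.~L. Bertozzi, T.~Laurent and F.~L\'eger, Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions, \emph{Math. Models Methods Appl. Sci.} 22 (2012), suppl.~1, 1140005.

\bibitem{CCH1} R.~Carles, K.~Carrapatoso and M.~Hillairet, Rigidity results in generalized isothermal fluids, \emph{Ann. H. Lebesgue} 1 (2018), 47--85.

\bibitem{CCH2} R.~Carles, K.~Carrapatoso and M.~Hillairet, Global weak solutions for quantum isothermal fluids, \emph{Ann. Inst. Fourier} 72 (2022).

\bibitem{CCH3} R.~Carles, K.~Carrapatoso and M.~Hillairet, Large-time behavior of compressible polytropic fluids and nonlinear Schr\"odinger equation, \emph{Quart. Appl. Math.} 80 (2022).

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y and H.~Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

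\bibitem{FP} E.~Feireisl and H.~Petzeltov\'a, Large-time behaviour of solutions to the Navier--Stokes equations of compressible flow, \emph{Arch. Ration. Mech. Anal.} 150 (1999), 77--96.

\bibitem{Haspot} B.~Haspot, Existence of global strong solutions in critical spaces for barotropic viscous fluids, \emph{Arch. Ration. Mech. Anal.} 202 (2011), 427--460.

\bibitem{Hoff} D.~Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, \emph{J. Differential Equations} 120 (1995), 215--254.

\bibitem{HPZ} G.~Hong, H.~Peng and C.~Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.

\bibitem{LiXin} J.~Li and Z.~Xin, Global well-posedness and large time asymptotic behavior of classical solutions to the compressible Navier--Stokes equations with vacuum, \emph{Ann. PDE} 5 (2019), paper no.~7.

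\bibitem{LL} E.~H. Lieb and M.~Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}, Oxford University Press, 1998.

\bibitem{LZ} Y.~Liu and P.~Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations, arXiv:2611.27830.

\bibitem{LXY} T.~Luo, Z.~Xin and T.~Yang, Interface behavior of compressible Navier--Stokes equations with vacuum, \emph{SIAM J. Math. Anal.} 31 (2000), 1175--1191.

\bibitem{PW} P.~I. Plotnikov and W.~Weigant, Isothermal Navier--Stokes equations and Radon transform, \emph{SIAM J. Math. Anal.} 47 (2015), 626--653.

\bibitem{SV} S.~Serfaty and J.~L. V\'azquez, A mean field equation as limit of nonlinear diffusions with fractional Laplacian operators, \emph{Calc. Var. Partial Differential Equations} 49 (2014), 1091--1120.

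\bibitem{Serre} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

\bibitem{Yu1} C.~Yu, Inertial limit of global weak solutions for compressible Navier--Stokes, arXiv:2603.11432.

\bibitem{Yu2} C.~Yu, Endpoint compactness and finite-energy weak solutions for the 2D isothermal compressible Navier--Stokes, arXiv:2610.12387.

\end{thebibliography}

\end{document}
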